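# Bounded generation of isotropic arithmetic groups of higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isotropic $S$-arithmetic group of higher rank over a number field is boundedly generated. In particular, so is every non-uniform irreducible lattice of higher rank. This completes the classification of boundedly generated $S$-arithmetic subgroups of simple groups over number fields. For simply connected groups we deduce that all words and all conjugacy classes have uniformly bounded width.

## 1. Introduction

A group is *boundedly generated* if it is a product of finitely many cyclic subgroups. The *width* of a subset $X$ is the least $N$ with $\langle X\rangle=(X\cup X^{-1}\cup\{1\})^N$.

Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $O$ the ring of $S$-integers. Let $G$ be an absolutely almost simple, simply connected $K$-group of matrices. Except in Corollary 2, we assume

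$$\operatorname{rank}_K G\ge 1,\qquad \sum_{v\in S}\operatorname{rank}_{K_v}G\ge 2. \tag{$*$}$$

It is a long-standing conjecture that $G(O)$ is then boundedly generated (see [AM2, AM3]). The main known cases are:

- Chevalley groups of rank at least 2, and most quasi-split groups of such rank (Carter–Keller [CK], Tavgen [Ta]);
- $\mathrm{SL}_2$ (Carter–Keller–Paige [Mo], Morgan–Rapinchuk–Sury [MRS]);
- many isotropic orthogonal groups (Erovenko–Rapinchuk [ER]);
- $\mathrm{SL}_d$, $d\ge3$, over certain orders in division algebras (Avni–Meiri [AM3]).

Infinite anisotropic $S$-arithmetic groups are never boundedly generated [CRRZ]. Uniform bounds on the width of words were proved for $\mathrm{SL}_n(\mathbb Z)$ by Avni–Meiri [AM1] and for Chevalley groups by Gvozdevsky [Gv]. Under GRH, [AM2] gives width bounds for some anisotropic spin groups.

Let $U^\pm$ be the unipotent radicals of two opposite minimal parabolic $K$-subgroups. Let $G(n)$ be the principal congruence subgroup of $G(O)$ of level $n$, and put $U^\pm(n)=U^\pm\cap G(n)$.

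**Theorem 1.** *There is $N$ such that, for every $n\ge1$, the set $(U^+(n)U^-(n))^N$ contains a subgroup of index at most $N$ in some $G(m)$. Consequently every $S$-arithmetic subgroup of $G(K)$ is boundedly generated.*

**Corollary 2.** *An infinite $S$-arithmetic subgroup of an absolutely almost simple $K$-group is boundedly generated if and only if $(*)$ holds. Every non-uniform irreducible lattice in a connected semisimple Lie group of real rank at least 2, with finite centre and no compact factors, is boundedly generated.*

**Theorem 3.** *For every $S$-arithmetic $\Gamma\le G(K)$ there is $c$ such that every conjugacy class of $\Gamma$, and the set of values of every word, has width at most $c$.*

Theorem 3 is the isotropic number field case of the conjectures of Avni and Meiri on conjugacy width and verbal width [AM2, §1]. All results are unconditional. The constants are not explicit and, unlike that of [Gv], depend on the arithmetic group.

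**Method and credit.** We solve a congruence subgroup problem in an ultrapower, a strategy due to Carter–Keller–Paige and Avni–Meiri. The main new steps are a bounded and continuous Kneser–Tits theorem (§3) and the construction of the elementary topology in $K$-rank one (§4). For $\mathrm{SL}_2$, the latter adapts ideas of Serre and Vaserstein. Section 5 follows the commuting-lifts method of Raghunathan and Prasad–Rapinchuk [PrR]. The reduction in §6 to subgroups over extension fields is modelled on Prasad and Raghunathan's work on the metaplectic kernel.

## 2. Preliminaries

Standard facts on approximation and Galois cohomology are in [PlR]. We write ${}^gx=gxg^{-1}$.

Let $T$ be the maximal $K$-split torus normalizing $U^\pm$, $M$ its centralizer, and $\mathfrak g_\gamma$ the root spaces. Let $\lambda$ be a strictly dominant cocharacter of $T$. Theorem 1 does not depend on the matrix realization, so we take $T$ diagonal. For the highest root $\beta$, the group $U_\beta=\exp\mathfrak g_\beta$ is central in $U^+$, and $\mathfrak g_\beta$ is an absolutely irreducible $M$-module.

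Recall that $RH(F)$ is the normal subgroup of *$R$-trivial* elements of $H(F)$, those joined to 1 by a rational curve.

**(F1)** For a field $F\supset K$, the groups $U^\pm(F)$ generate a normal subgroup $G(F)^+$, whose proper normal subgroups are central (Tits). It equals $G(F)$ if $F$ is local or $G_F$ is quasi-split. It always equals $RG(F)$ [Gi, Théorème 7.2].

**(F2)** If $1\in X=X^{-1}$ and $k$ translates of $X$ cover $\langle X\rangle$, then $\langle X\rangle=X^{3k}$ [Gv, Lemma 3.1].

**(F3)** Suppose $\operatorname{rank}_KG\ge2$ and let $\alpha$ be a root. Put $\mathfrak p=\bigoplus_{\gamma\notin\mathbb Q\alpha}\mathfrak g_\gamma$. Then $\mathfrak p+[\mathfrak p,\mathfrak p]$ is a nonzero ideal, so it is $\mathfrak g$. Hence $\mathfrak g_\alpha$ has a basis of brackets $[X,Y]$ of root vectors in $\mathfrak p$. By the Malcev correspondence, for some integer $k>0$, the element $\exp(kt_1t_2[X,Y])$ is a fixed product of commutators of words in $\exp t_1X$ and $\exp t_2Y$. This identity takes place in a Weyl conjugate of $U^+$.

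**(F4)** Suppose $\operatorname{rank}_KG=1$, with simple root $\alpha$. Then $U^\pm/[U^\pm,U^\pm]=\mathfrak g_{\pm\alpha}$ is a $K$-irreducible $M$-module. We write $u\mapsto\bar u$ for the projection.

For a commutative $K$-algebra $R$, a $T(R)$-invariant subgroup of $\mathfrak g_\gamma(R)$ is an $R$-submodule. Indeed, for each $j$, every element of $R$ is a signed sum of $j$-th powers.

**Lemma 2.1.** *There are $N$ and a finite set of places $\Sigma\supset S$ such that:*

1. *for neighbourhoods $\mathcal V^\pm$ of 1 in $U^\pm(K_v)$, the set $(\mathcal V^+\mathcal V^-)^N$ is a neighbourhood of 1 in $G(K_v)$;*
2. *for $v\notin\Sigma$, $G$ is reductive over $O_v$ and $G(O_v)=(U^+(O_v)U^-(O_v))^N$;*
3. *for all $v$, $G(K_v)=(U^+(K_v)U^-(K_v))^N$.*

*Proof.* Some product map $(U^+\times U^-)^k\to G$ is dominant, hence smooth on a dense open set. So $(\mathcal V^+\mathcal V^-)^k$ has an interior point, and (1) follows.

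By Lang–Weil and Hensel's lemma, for almost all $v$ the image of the $O_v$-points contains the preimage of a subset of $G(k_v)$ of density at least a fixed $\delta>0$. By (F2), this image boundedly generates a subgroup of index at most $1/\delta$ that contains the kernel of reduction. For almost all $v$, the quasi-simple group $G(k_v)$ has no proper subgroup of such index. This gives (2).

For $v\notin\Sigma$, $G$ is quasi-split over $K_v$, and (F1) applied to ultraproducts gives (3). For each remaining $v$, the Cartan decomposition and (1) reduce (3) to the elements $\gamma^\vee(t)$, where $\gamma$ is a $K_v$-root. Each is a product of six root elements, and each root group is Weyl conjugate into $U^+$. ∎

We enlarge $\Sigma$ to contain all places of small residue characteristic.

## 3. A bounded and continuous Kneser–Tits theorem

For a finite set of places $V$, put $K_V=\prod_{v\in V}K_v$.

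**Proposition 3.1.** *There are $G(K)$-conjugates $U_1,\dots,U_r$ of $U^+$ with the following property. For every finite $V$ and every neighbourhood $\mathcal V$ of 1 in $G(K_V)$, the product $\prod_i(U_i(K)\cap\mathcal V)$ contains all elements of $G(K)$ sufficiently close to 1 at $V$. Taking $V=\emptyset$, we have $G(K)=U_1(K)\cdots U_r(K)$.*

We will make the generic point of $G$ $R$-trivial over a tower of varieties that satisfy approximation. We use the *norm principle* of Gille and Merkurjev [Me]: if $\phi:H\to Q$ is a homomorphism from a connected reductive group onto a torus, with connected kernel, and $E/F$ is a finite extension in characteristic 0, then
$$N_{E/F}\,\phi(RH(E))\subset\phi(RH(F)).$$

Call a variety over a field $F\supset K$ *special* if it is one of the following:

- a homogeneous space of a simply connected semisimple group, with simply connected semisimple (possibly trivial) geometric stabilizers;
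- $\operatorname{Res}_{E/F}\mathcal B$, where $E/F$ is finite étale and $\mathcal B$ is the variety of Borel subgroups of $G$.

If $X$ is special over $K$ and $\Sigma'\supset\Sigma$ is finite, then
$$X(K)\text{ is dense in }X(K_{\Sigma'}).\tag{3.1}$$
Indeed, varieties of the first kind have points at all finite places and satisfy the Hasse principle and weak approximation ([Bo1, §7], [Bo2]). Those of the second kind have points outside $\Sigma$, satisfy the Hasse principle (Harder), and are rational if they have a point.

**The field $\Omega$.** Let $F_0=K(G)$ and let $\xi\in G(F_0)$ be the generic point. For $v\in\Sigma$, choose a $K$-embedding $F_0\to K_v$ that sends $\xi$ very close to 1.

Suppose a countable field $F$ is embedded in $K_v$, and a special $F$-variety $X$ has a $K_v$-point. By Baire's theorem some $K_v$-point is generic over $F$, so the embedding extends to $F(X)$. We can therefore adjoin function fields of special varieties one at a time, obtaining a tower $F_0\subset F_1\subset\cdots$. We arrange that its union $\Omega$, embedded in each $K_v$ for $v\in\Sigma$, satisfies:

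> A special $\Omega$-variety with points over $K_v$ for all $v\in\Sigma$ has an $\Omega$-point.

The field $K$ is algebraically closed in $\Omega$. For a finite extension $E/\Omega$, call the factors of $E\otimes_\Omega K_v$, $v\in\Sigma$, the *completions* of $E$. By Weil restriction, the same local–global principle holds over $E$.

**Lemma 3.2.** *Let $E/\Omega$ be finite. Then $H(E)=RH(E)$ if $H$ is simply connected of type $A$ or $C$, or is the semisimple spin group of a quadratic form or of a quaternionic skew-hermitian form.*

*Proof.* Groups of type $C$ are rational, by the Cayley transform.

*Inner type $A$.* Commutators of $D^\times$ are $R$-trivial in $\mathrm{SL}_1(D)$. So it suffices to prove $SK_1(D)=1$, and Wang's induction does this.

By the standard reductions, which allow extensions of degree prime to $p$, we may assume that $D$ is a division algebra of $p$-power degree, and that the given $a\in \mathrm{SL}_1(D)$ centralizes a cyclic subfield $L/E$ of degree $p$. Let $\sigma$ generate the Galois group, and let $D_1$ be the centralizer of $L$. Then $t=\operatorname{Nrd}_{D_1}a$ has norm 1, so $t=e/\sigma(e)$ for some $e\in L^\times$.

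We may choose $e$ to be a reduced norm from $D_1$ in every completion. This is automatic if $p$ is odd, or if $t=-1$, since then $D_1$ splits at all real completions. Otherwise $p=2$, and $e=1+t$ works. The local–global principle gives $e=\operatorname{Nrd}_{D_1}z$. If $b\in D^\times$ induces $\sigma$, then $a[z,b]^{-1}\in\mathrm{SL}_1(D_1)$, and induction applies.

*Outer type $A$* (compare [CM]). Let $H=\mathrm{SU}(D,\tau)$, where $D$ is simple with centre $L$. Define $E$-groups
$$H_1=\{b\in D^\times:\operatorname{Nrd}b=\overline{\operatorname{Nrd}b}\},\qquad H_2=\{(u,b)\in \mathrm U(D,\tau)\times D^\times:\operatorname{Nrd}u=\operatorname{Nrd}b/\overline{\operatorname{Nrd}b}\}.$$
Both projections of $H_2$ are surjective on points over every extension field. For the first, take $b=z+\bar zu$ with $z$ a general central element. For the second, apply the norm principle to the reduced norm on $\mathrm U(D,\tau)$ and the quadratic extension given by $L$.

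The targets of these projections are rational, and the kernels are $H_1$ and $H$. So $H$ and $H_1$ are stably birational and have equally many $R$-classes [CTS, Proposition 11].

Let $b\in H_1(E)$. The variety $\{e=\tau(e):\operatorname{Nrd}e=\operatorname{Nrd}b\}$ is special: geometrically it is $(\mathrm{SL}_d\times\mathrm{SL}_d)/\mathrm{SL}_d$. It has local points. Where $L$ splits, use $b$. Elsewhere $D$ splits, and a diagonal matrix will do. So it has an $E$-point $e$. The line from 1 to $e$ shows $e\in RH_1(E)$, and $be^{-1}\in\mathrm{SL}_1(D)$ is $R$-trivial.

*Spin groups.* Let $H=\operatorname{Spin}(V,f)$. Put $d=4$ in the quadratic case and $d=3$ in the skew-hermitian case. If $\dim V\le d$, all factors of $H$ have type $A$. For larger $V$ we use induction.

The product of the groups of points of $H$ over the archimedean completions is connected. By unirationality, the closure of $RH(E)$ in it is open, hence everything. So we may assume that the given $g\in H(E)$ is close to 1 there.

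Fix an anisotropic vector $x$. Choose a nondegenerate subspace $W$ of dimension $d$ containing $x$ and $gx$. Then $\{k\in\operatorname{Spin}(W):kx=gx\}$ is a torsor under the simply connected semisimple group $\operatorname{Spin}(W\cap x^\perp)$.

This torsor has points in non-real completions, by Kneser's theorem. In a real completion, normalizing the segment from $x$ to $gx$ gives a path in $\{y\in W:f(y,y)=f(x,x)\}$. Real orbits in this variety are open and closed, so the torsor has real points too. Hence it has an $E$-point $k$. Both $k$ and $k^{-1}g\in\operatorname{Spin}(x^\perp)$ are $R$-trivial. ∎

**Lemma 3.3.** $\xi\in G(\Omega)^+$.

*Proof.* Write $\xi=u^-mu^+$ with $m\in M(\Omega)$. Let $M'$ be the derived group of $M$. By Tits's tables over number fields [Ti], $M'$ has no exceptional or trialitarian factor. Since algebras of exponent 2 over number fields have index 2, $M'$ is a product of Weil restrictions of groups in Lemma 3.2. By (F1), it suffices to show that $\phi(m)\in\phi(RM(\Omega))$, where
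$$\phi:M\to Q=M/M'=\prod_i\operatorname{Res}_{L_i/K}\mathbb G_m$$
is given by the fundamental weights.

If $G$ is quasi-split over a field $E$, then $\phi$ has a homomorphic section over $E$, given by simple coroots. Hence $\phi(RM(E))=Q(E)$. If also $E$ is finite over $L_i\Omega$, the norm principle shows that $\phi(RM(\Omega))$ contains $N_{E/L_i\Omega}(E^\times)$ in the $i$-th factor.

Fix in advance a splitting field $L_i[t]/(f_i)$ of $G$, with $f_i$ monic and $f_i(0)\ne0$. The $i$-th coordinate $\mu$ of $\phi(m)$ is close to 1 at $\Sigma$. Put $f=f_i+(\mu-1)f_i(0)$. By Krasner's lemma, $G$ splits over all completions of the étale algebra $L_i\Omega[t]/(f)$. By the local–global principle, $G$ is quasi-split over each factor of this algebra. So $\mu=f(0)/f_i(0)$ is a quotient of products of the norms above. ∎

*Proof of Proposition 3.1.* By Lemma 3.3, $\xi$ is a product of elements of $U^\pm(F_j)$ for some $j$. Spread out the tower $F_j/F_0$. We obtain a smooth morphism $p:Y\to G$, with $Y(K_\Sigma)\neq\emptyset$, and morphisms $u_i:Y\to U^\pm$ with $p=u_1\cdots u_r$.

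The map $p$ is a composite of open immersions and smooth maps whose fibres over $K$-points are special. By (3.1) and the implicit function theorem, $Y_g(K)$ is dense in $Y_g(K_{\Sigma'})$ for all $g\in G(K)$ and all finite $\Sigma'\supset\Sigma$. Weak approximation for $G$ then gives a point $y_0\in Y(K)$. Put $a_i=u_1(y_0)\cdots u_i(y_0)$.

If $g$ is close to 1 at $\Sigma\cup V$, there is $y\in Y(K)$, close to $y_0$ there, with $p(y)=g\,p(y_0)$. Then
$$g=\prod_i{}^{a_{i-1}}\big(u_i(y)u_i(y_0)^{-1}\big),$$
which has the required form.

Suppose $g$ is close to 1 only at $V$. By Lemma 2.1(3) and weak approximation in $U^\pm$, multiplying by $2N$ elements of $U^\pm(K)$ close to 1 at $V$ brings $g$ close to 1 at $\Sigma\cup V$. ∎

## 4. The elementary topology

### Subgroups in rank one

We use two matrix identities. In $\mathrm{SL}_2$, let $x(a)$ and $y(b)$ be the upper and lower elementary matrices, and let $h(t)=\operatorname{diag}(t,t^{-1})$. Then
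$$x(a)y(b)=y(b/t)\,h(t)\,x(a/t),\qquad t=1+ab.\tag{I}$$

Let $\mathrm{SU}_3(L/E)$ be the group of the form $z_1\bar z_3+z_2\bar z_2+z_3\bar z_1$. For $t\bar t=1$ and $b\in\mathbb Q^\times$, put $d(t)=\operatorname{diag}(1,t,1)$ and
$$x_b(t)=\begin{pmatrix}1&(1-\bar t)/b&(t-1)/b^2\\0&1&(t-1)/b\\0&0&1\end{pmatrix},\qquad y_b(t)=\begin{pmatrix}1&0&0\\b(1-t)&1&0\\b^2(t-1)&b(\bar t-1)&1\end{pmatrix}.$$
The matrices $x_b(t)d(t)$ and $y_b(\theta)d(\theta)$ are unitary reflections in the orthogonal vectors $(1/b,1,0)$ and $(0,1,-b)$. They commute, so
$$x_b(t)\cdot{}^{d(t)}y_b(\theta)=y_b(\theta)\cdot{}^{d(\theta)}x_b(t).\tag{II}$$
Also $x_1(t)^{-1}={}^{d(t)}x_1(t^{-1})$.

**Lemma 4.1.** *Suppose $\operatorname{rank}_KG=1$. There is a homomorphism $\rho:\operatorname{Res}_{E/\mathbb Q}H\to\operatorname{Res}_{K/\mathbb Q}G$ with finite kernel, of one of two types:*

- *(I) $H=\mathrm{SL}_2$ and the ring $B$ has infinitely many units. Here either $E=K$, $B=O$ and $\rho$ is defined over $K$, or $S$ is archimedean and $B$ is the ring of integers of $E$.*
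- *(II) $H=\mathrm{SU}_3(L/E)$, $S$ is archimedean, and the ring of integers $B$ of $L$ has infinitely many units of norm 1 over $E$.*

*It maps the diagonal torus into $M$. It maps the triangular unipotent groups into $U^\pm$, but not into $[U^\pm,U^\pm]$.*

*Proof.* If $O^\times$ is infinite, apply the graded Jacobson–Morozov theorem to a nonzero element of $\mathfrak g_\alpha(K)$.

Otherwise $S=\{\infty\}$ is a single place. By the main theorem of [CLM], $\operatorname{Res}_{K/\mathbb Q}G$ has a subgroup isogenous to one of the listed groups. After conjugation it has the required properties, unless it is of type I and lies in $G_{2\alpha}=\langle\exp\mathfrak g_{\pm2\alpha}\rangle$.

In that case $G_{2\alpha}$ has $K_\infty$-rank at least 2, so $\dim\mathfrak g_{2\alpha}>1$. By [Ti], the exceptional candidates for $G$ are $F_{4,1}^{21}$ and ${}^2E_{6,1}^{29}$. For these, $G_{2\alpha}$ is the spin group of a form of Witt index 1 and dimension 9 or 10. By Hasse–Minkowski its $K_\infty$-rank is 1, a contradiction.

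So $G=\mathrm{SU}(f)$ for an isotropic hermitian form $f$ of dimension at least 3 over a noncommutative division algebra $D$. The involution is unitary, or is the canonical involution of a quaternion algebra. After scaling, $f$ contains the ternary form above.

In the quaternion case, $D$ splits at $\infty$. A maximal subfield $L$ split at $\infty$ gives type II.

In the unitary case, the centre $L$ gives type II unless $K=\mathbb Q$ and $L$ is imaginary. In that event, approximate a real diagonal matrix with distinct eigenvalues by a symmetric $e\in D$. The field $E=\mathbb Q(e)$ is totally real of degree at least 2, and $\mathrm{SL}_2\to\mathrm{SO}_3$ over $E$ gives type I. ∎

We omit $\rho$ from the notation.

**Lemma 4.2.** *There is $w\geq1$ with the following property. Let $\epsilon\in(B^\times)^w$ and $Q\ge1$. Let $\mathcal C(\epsilon,Q)$ be the set of positive integers $c\equiv1 \pmod Q$ for which some power $t$ of $\epsilon$ satisfies*
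$$t\equiv\epsilon \pmod Q,\qquad t\equiv1\pmod{c^2}.$$
*Then the signed sums of six elements of $\mathcal C(\epsilon,Q)$ contain a nonzero ideal of $\mathbb Z$.*

*Proof.* Let $f$ be the factorial of the degree of the fraction field of $B$. For each prime $\ell$, choose $r_\ell$ prime to $\ell$ so that $w_\ell=v_\ell(r_\ell^f-1)$ is minimal. Almost all $w_\ell$ vanish. Put $w=\prod\ell^{w_\ell}$.

Let $e$ be the order of $\epsilon$ modulo $Q$. Let $Q'$ be divisible by $2Q$, by the discriminant, and by $\ell^{w_\ell+1}$ for all $\ell\mid e$. Choose $r$ prime to $Q'$ and congruent to $r_\ell$ modulo these prime powers.

For a prime $p\equiv r^{\pm1}\pmod{Q'}$, the exponent of $(B/p^4)^\times$ divides $p^3(p^f-1)$. So the order of $\epsilon$ modulo $p^4$ is prime to $e$. Fix a prime $p_0\equiv r^{-1}$. By the Chinese remainder theorem, $p_0p\in\mathcal C(\epsilon,Q)$ for all primes $p\equiv r$.

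By Vinogradov's theorem in progressions [Ay], every large integer congruent to $3r$ modulo $Q'$ is a sum of three such primes. Taking differences gives $p_0Q'\mathbb Z$. ∎

In rank one, fix such an $\epsilon$ of infinite order. In type II, take it to be a $3w$-th power of a norm one unit. Then conjugation by $d(\epsilon)$ is induced by a diagonal element of $H$.

### Passing to an ultrapower

Until the end of §6, we work in a nonprincipal ultrapower over $\mathbb N$. Put $\mathcal K={}^*K$ and $\mathcal G=G(\mathcal K)$. Let $\mathbb A$ be the ultrapower of the ring of adeles away from $S$.

Levels $n$ now lie in ${}^*\mathbb N$, and the congruence subgroups of these levels define the topologies on rational and adelic points. Sets of places are internal and disjoint from $S$. *Hyperfinite* means an ultraproduct of finite sets. The approximation theorems and the results above hold by Łoś's theorem.

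Generation is always meant abstractly, by products of standard finite length. Put
$$\mathcal E(n)=\langle U^+(n),U^-(n)\rangle.$$
By Proposition 3.1, $\mathcal G=G(\mathcal K)^+$.

**Proposition 4.3.** *The groups $\mathcal E(n)$ form a neighbourhood base at 1 for a group topology on $\mathcal G$.*

*Proof.* Let $\mathcal S\le\mathcal G$ be the stabilizer, under conjugation, of the filter generated by the $\mathcal E(n)$. It contains the normalizer of $T$. We must show $\mathcal S=\mathcal G$.

Suppose $\operatorname{rank}_KG\ge2$ and let $\alpha$ be a root. By (F3), the same filter is obtained from small elements of $\exp\mathfrak g_\gamma$ with $\gamma\notin\mathbb Q\alpha$. The commutator formula then shows that $\exp\mathfrak g_\alpha(\mathcal K)\subset\mathcal S$, as required.

Now let the rank be one. For $x\in U^+(\mathcal K)$ define
$$D_n(x)=\{y\in U^-(n):x^{-1}yx\in \mathcal E(n)\},$$
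$$\mathfrak d_n(x)=\{Y\in\mathfrak g_{-\alpha}(\mathcal K):k\,{}^*\mathbb Z\,Y\subset\overline{D_n(x)}\text{ for some }k\in{}^*\mathbb N\}.$$
Here the bar is the projection of (F4). Both sets depend only on $xU^+(n)$.

The $\mathfrak d_n(x)$ are ${}^*\mathbb Q$-subspaces of a finite-dimensional space, and they decrease as $n$ becomes more divisible. So they stabilize at a subspace $\mathfrak d(x)$. For $m\in M(\mathcal K)$ we have $\mathfrak d({}^mx)=\operatorname{Ad}(m)\mathfrak d(x)$.

*Step 1: there is $x_0$ with $\bar x_0\ne0$ and $\mathfrak d(x_0^{\pm1})\ne0$.* Given $n$, choose $q$ so that triangular unipotent elements of $H$ of level $q$ map into $U^\pm(n)$.

In type I take $x_0=x(1)$. By (I), $h(t)\in\mathcal E(n)$ for every unit $t\equiv1\pmod{q^2}$. Choose a power $\theta\ne1$ of $\epsilon$ with $\theta\equiv1\pmod{q^2}$, and an integer $Q$ divisible by $q(\theta-1)$. For $c\in\mathcal C(\theta,Q)$, with $t$ as in Lemma 4.2, put
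$$b=\pm(\theta-1)c,\qquad a=(t-1)/b.$$
Then $a$ is integral and $a\equiv\pm1\pmod q$. By (I),
$$x(a)y(b)x(-a)=y(b/t)\,h(t)\,x(a/t-a)\in\mathcal E(n).$$
So $y(b)\in D_n(x_0^{\mp1})$ for all such $c$. By Lemma 4.2, $\mathfrak d_n(x_0^{\mp1})\ne0$.

In type II take $x_0=x_1(\epsilon)$. Choose a power $\theta\ne1$ of $\epsilon$ with $\theta\equiv1\pmod q$. For $c\in\mathcal C(\epsilon,q)$ and the corresponding $t$, the matrix $x=x_c(t)$ is integral and congruent to $x_0$ modulo $q$. Put $y=y_c(\theta)$. By (II),
$$x^{-1}yx={}^{d(t)}y\cdot({}^{d(\theta)}x)^{-1}x\in \mathcal E(n).$$
So $\overline{D_n(x_0)}$ contains $c\,\overline{y_1(\theta)}$ for all such $c$, and $\mathfrak d_n(x_0)\ne0$. The same holds for $x_1(\epsilon^{-1})$, which is $M(K)$-conjugate to $x_0^{-1}$.

*Step 2: if $\mathfrak d(x)\ne0$, then $\mathfrak d(x)=\mathfrak g_{-\alpha}(\mathcal K)$.* Fix $n$. Let $\mathcal P$ be the set of primes dividing $n$ or a common denominator of $x$. Let $m\in M(\mathcal K)$ be close to 1 above $\mathcal P$.

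Choose $\ell\in{}^*\mathbb N$ close to 1 at $\mathcal P$, and highly divisible by the other primes in the denominator of ${}^mx$. Then ${}^{\lambda(\ell)m}x\in xU^+(n)$. Since $\lambda(\ell)$ acts on $\mathfrak g_{-\alpha}$ by a rational scalar, $\operatorname{Ad}(m)\mathfrak d(x)\subset\mathfrak d_n(x)$. These $m$ are Zariski dense in $\operatorname{Res}_{K/\mathbb Q}M$, so (F4) gives the claim.

*Step 3: if $\mathfrak d(x)=\mathfrak g_{-\alpha}(\mathcal K)$, then every $D_n(x)$ is open in $U^-(\mathcal K)$.* The group $\overline{D_n(x)}$ contains an internal lattice over the ring of integers $O_K$. Write $O=O_K[1/\eta]$. For sufficiently divisible $k$, all $\lambda(\eta^{kj})$ with $j\in{}^*\mathbb Z$ normalize $D_n(x)$. So $\overline{D_n(x)}$ contains an internal $O$-lattice, and is open.

Taking commutators, $D_n(x)$ contains an open subgroup $Z$ of $[U^-,U^-]$. Choose a multiple $n'$ of $n$ with $U^-(n')\cap[U^-,U^-]\subset Z$. The elements $y\in U^-(n')$ with $\bar y\in\overline{D_{n'}(x)}$ form an open subgroup. It lies in $D_{n'}(x)Z\subset D_n(x)$.

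These steps give $x_0\in\mathcal S$. By (F4), the $M(\mathcal K)$-conjugates of $x_0$ generate $U^+(\mathcal K)$. Hence $\mathcal S=\mathcal G$. ∎

## 5. Centrality

Let $\widehat{\mathcal G}$ be the two-sided completion of $\mathcal G$ in this topology. Since $\mathcal E(n)\cap U^\pm=U^\pm(n)$, the inclusions of $U^\pm(\mathcal K)$ extend to continuous homomorphisms $s:U^\pm(\mathbb A)\to\widehat{\mathcal G}$. The same holds, compatibly, for the Weyl conjugates of $U^+$.

Let $\widetilde G$ be the subgroup generated by $s(U^\pm(\mathbb A))$. It contains $\mathcal G$ as a dense subgroup. The map $\mathcal G\to G(\mathbb A)$ extends continuously to completions, and the extension is a left inverse to $s$. By Lemma 2.1 we obtain an exact sequence
$$1\to C\to\widetilde G\xrightarrow{\ \pi\ }G(\mathbb A)\to1$$
with $\pi$ continuous and open. For hyperfinite $V$, write $\mathbb A=K_V\times\mathbb A^V$.

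**Lemma 5.1.** *Let $V$ be the set of places above a hyperfinite set $\mathcal P$ of primes. Then $s(U_\beta(K_V))$ commutes with $s(U^-(\mathbb A^V))$.*

*Proof.* Suppose $\operatorname{rank}_KG\geq2$. For $\gamma\notin\mathbb Q\beta$, both $U_\beta$ and $\exp\mathfrak g_\gamma$ lie in a common Weyl conjugate of $U^+$. So their lifts at disjoint sets of places commute. Now apply (F3).

Let the rank be one. By continuity, we may replace $\mathbb A^V$ by $K_{V'}$, where $V'$ lies above a hyperfinite set $\mathcal P'$ disjoint from $\mathcal P$.

We construct internal sequences. Choose $l_j$ divisible by $j!$ with $\epsilon^{l_j}\equiv1\pmod{(j!)^3}$. Let $b_j$ be the $\mathcal P$-part of $l_j$ times the part of $j!$ prime to $\mathcal P\cup\mathcal P'$. Put
$$t_j=\epsilon^{l_j^2},\qquad a_j=(t_j-1)/b_j^2.$$
At a prime of $B$ above $\mathcal P$, we have $|a_j|=|\log\epsilon|\ne0$ for large $j$. At all other primes, $a_j$ is divisible by $j!$. By compactness in each coordinate of the ultrapower, a subsequence of $(t_j,a_j,b_j)$ converges adelically to some $(1,a,b)$. Here $a$ is invertible above $\mathcal P$ and zero elsewhere, while $b$ is invertible above $\mathcal P'$ and zero elsewhere.

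In type I, apply (I) to $(a_j,b_j^2)$. Since $h(t_j)\to1$ in $\mathcal G$, the lifts of $x=x(a)$ and $y=y(b^2)$ commute.

In type II, apply (II) to $b_j$, $t_j$ and $\theta=\epsilon$. Since $(t_j-1)/b_j\to ab=0$, the matrices $x_{b_j}(t_j)$ tend to the central unipotent matrix $x$ with corner $a$. This commutes with $d(\epsilon)$. So the lifts of $x$ and $y=y_b(\epsilon)$ commute.

The group $M$ has weak approximation, because $G$ does and $G$ is birational to $U^-\times M\times U^+$. Conjugating by $M(\mathcal K)$ and taking limits, we may conjugate $x$ by $M(K_V)$ and $y$ by $M(K_{V'})$ independently, and the lifts still commute.

The diagonal torus of $H$ changes $b$ to 1 and multiplies $a$ by any square. So we can make $x$ and $y$ the components of $\mathcal K$-rational elements. By (F4) and the irreducibility of $\mathfrak g_\beta$, their conjugates generate groups containing $U_\beta(K_V)$ and $U^-(K_{V'})$. ∎

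Let $\mathcal N_V$ be the closed subgroup of $\widetilde G$ generated by the $\mathcal G$-conjugates of $s(U^+(\mathbb A^V))$. It is normal, because $\mathcal G$ is dense.

**Lemma 5.2.** *$C\subset\mathcal N_V$ for every hyperfinite $V$.*

*Proof.* Let $\Lambda$ be an open subgroup of $\widetilde G$, and let $U_i$ be as in Proposition 3.1. Splitting an element of $U_i(\mathcal K)$ into its parts at $V$ and away from $V$ shows that it lies in $\mathcal N_V\Lambda$ if it is close to 1 at $V$. By Proposition 3.1, $\mathcal N_V\Lambda$ contains some $G(m)$.

Being open, $\mathcal N_V\Lambda$ is closed. It therefore contains the closure of $G(m)$, which contains $C$. Now intersect over all $\Lambda$. ∎

**Proposition 5.3.** *$C$ is central in $\widetilde G$.*

*Proof.* Let $V$ be as in Lemma 5.1. By the Bruhat decomposition, $\mathcal N_V$ is topologically generated by the $U^+(\mathcal K)$-conjugates of $s(U^\pm(\mathbb A^V))$. Since $U_\beta$ is central in $U^+$, the group $s(U_\beta(K_V))$ centralizes $\mathcal N_V$, and hence $C$.

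The centralizer of $C$ is closed and normal. Letting $V$ vary, we see that it contains $U_\beta(\mathcal K)$. By (F1) it contains $\mathcal G$, so it is $\widetilde G$. ∎

## 6. Finiteness of the kernel

Fix $n$. Let $\widetilde{\mathcal E}$ be the closure of $\mathcal E(n)$ in $\widetilde G$. Dividing by $C\cap\widetilde{\mathcal E}$ gives a central extension
$$1\to A\to G^\sharp\to G(\mathbb A)\to1.$$
It has a homomorphic section $s$ over $\mathcal G$. The group $\widetilde{\mathcal E}$ gives a continuous homomorphic section $\sigma$ over the open subgroup $\mathcal U=\pi(\widetilde{\mathcal E})$. The homomorphism
$$\chi:\mathcal G\cap\mathcal U\to A,\qquad\chi(g)=s(g)\sigma(g)^{-1},\tag{6.1}$$
has kernel $\mathcal E(n)$. Let $\kappa:H_2(G(\mathbb A))\to A$ be the class of the extension, where $H_2$ is integral homology of abstract groups. We will prove that $A$ is finite.

### Reduction to a long root

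We use the canonical lifts of unipotent subgroups [St, De]. Over a $\mathbb Q$-algebra, the value at 2 of a strictly dominant cocharacter acts on $H_1$ and $H_2$ of a maximal unipotent subgroup with eigenvalues $2^j$, $j>0$. So a central extension has a unique torus-equivariant splitting over that subgroup, and likewise over each root group. We denote these lifts by tildes.

For $\mathrm{SL}_2$, put
$$\tilde w(t)=\tilde x(t)\tilde y(-1/t)\tilde x(t),\qquad \tilde h(t)=\tilde w(t)\tilde w(1)^{-1},\qquad \{t,u\}=\tilde h(t)\tilde h(u)\tilde h(tu)^{-1}.$$

**Lemma 6.1.** *Let $F$ be an ultraproduct of fields $K_v$ with $v\notin\Sigma$, and let $O_F$ be its valuation ring. Let $H\cong\mathrm{SL}_2$ be the highest root subgroup of the quasi-split group $G_{O_F}$. A central extension of $G(F)$ that splits over $H(F)$ and over $G(O_F)$ is split.*

*Proof.* In this proof $TU$ is a Borel subgroup over $O_F$, $T_s$ is the split part of $T$, and roots are relative to $T_s$. The given splittings agree with the canonical lifts on root groups, since the difference is a torus-invariant homomorphism.

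The preimage $\widehat T$ of $T(F)$ is abelian. Indeed, it normalizes the unique lift of each Weyl conjugate of $H(F)$, and so centralizes the lifted diagonal torus. These tori generate $T_s(F)$, and $T(F)=T_s(F)T(O_F)$.

For a simple root $a$ and $1\ne u\in U_a(F)$, let $\tilde w_a(u)$ be the element of $\widetilde U_{-a}\tilde u\widetilde U_{-a}$ that lies over the normalizer of $T$. Let $\widehat N_a$ be the group these elements generate. We claim that $\widehat N_a$ injects into $G(F)$. There are three cases for the rank one subgroup $G_a$.

(i) *$G_a$ is conjugate to $H$.* The claim holds by hypothesis.

(ii) *$G_a=\mathrm{SL}_2(L)$ with $L/F$ unramified, and $\langle a,\mu\rangle=1$ for a cocharacter $\mu$ of $T_s$.* For $u\in F^\times$, conjugation by $\mu(u)$ sends $\tilde h(t)$ to $\tilde h(tu)\tilde h(u)^{-1}$. As $\widehat T$ is abelian, $\tilde h(tu)=\tilde h(t)\tilde h(u)$. The map $\tilde h$ is also multiplicative on $O_L^\times$, and $L^\times=F^\times O_L^\times$. So $\tilde h$ is a homomorphism, and the claim follows.

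(iii) *$G_a$ is an unramified $\mathrm{SU}_3$, and $G_{2a}$ is conjugate to $H$.* Consider the lifts of $(T\cap G_a)(O_F)$ and of the monomial matrices of $G_{2a}(F)$. The first normalizes the second, and they agree on the overlap. So they generate a group $N'$ that injects into $G(F)$. We show $\tilde w_a(u)\in N'$.

Conjugating by $N'$, we may assume that the corner entry of $u$ has valuation $0$ or $-1$. In the first case the Bruhat decomposition of $u$ takes place in $G(O_F)$.

In the second case $u=u_0z$, with $u_0$ integral and $z\in U_{2a}$. We have $z=z'\nu z''$ in $G_{2a}$, where $\nu$ is monomial and $z',z''\in U_{-2a}$ reduce to 1. Write $u_0z'=u_1^-t_1u_1$ in the big cell of $G_a(O_F)$. Then
$$u=u_1^-\cdot t_1\nu\cdot(\nu^{-1}u_1\nu)z'',$$
and each step of this computation lifts. This proves the claim.

Since $T$ is the direct product of the tori $T\cap G_a$, the group $T'=\prod_a(\widehat N_a\cap\widehat T)$ injects into $T(F)$. It is normal in $\widehat N=\langle\widehat N_a\rangle$, because $\widehat T$ normalizes each $\widehat N_a$.

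A lift of a Weyl element taking a simple root $a$ to a simple root $a'$ conjugates $\widehat N_a$ to $\widehat N_{a'}$. So the Coxeter relations hold in $\widehat N/T'$, and $\widehat N$ injects into $G(F)$. The usual Bruhat computation now shows that $\widetilde U\widehat N\widetilde U$ is a subgroup mapping isomorphically onto $G(F)$. ∎

**Lemma 6.2.**

1. *Let $W$ be hyperfinite and disjoint from $\Sigma$. Then $H_2(G(K_W))$ is generated by the images of $H_2(G(O_W))$ and of $H_2(\mathrm{SL}_2(K_W))$, the latter through the highest root subgroups.*
2. *If $R$ is a hyperfinite product of nonarchimedean local fields of characteristic 0, the symbol $\{t,u\}\in H_2(\mathrm{SL}_2(R))$ is bimultiplicative.*

*Proof.* All the groups involved are perfect. By the Künneth formula, their $H_2$ is additive over finite internal partitions of the index set.

For an ultrafilter on the internal subsets of the index set, the direct limit of the corresponding factor rings is an ultraproduct $F$ of local fields. Homology commutes with direct limits. By compactness of the space of ultrafilters, it suffices to prove both statements for such $F$.

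Then (1) is Lemma 6.1. For (2), the kernel of $H_2(\mathrm{SL}_2(F))\to K_2(F)$ is $I^3(F)$, where $I$ is the fundamental ideal of the Witt ring [Su, §6]. This vanishes, because five-dimensional quadratic forms over $F$ are isotropic. ∎

### Globalizing the long root

**Lemma 6.3.** *For $W$ as above, there are an internal extension $E/\mathcal K$ of degree at most $\dim\mathfrak g_\beta$ and a homomorphism $\varphi:\operatorname{Res}_{E/\mathcal K}\mathrm{SL}_2\to G$, mapping the two root groups into $U^\pm$, with the following property. Each $v\in W$ has an extension of local degree one to $E$ whose factor $\mathrm{SL}_2(K_v)$ maps onto a conjugate of the highest root subgroup.*

*Proof.* It suffices to treat finite $W$ over $K$. The spaces $\mathfrak g_{\pm\beta}$ generate an absolutely simple, 3-graded Lie algebra of $K$-rank one. Choose an $\mathfrak{sl}_2$-triple $(X,h,Y)$ with $X\in\mathfrak g_\beta$ and $Y\in\mathfrak g_{-\beta}$.

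By the Tits–Koecher construction [Ja, Ch. VIII], $J=\mathfrak g_\beta$ is a central simple Jordan algebra under $a\circ b=\frac12[[a,Y],b]$. Its rank one elements form the orbit of a highest weight vector, so they are long root elements of $\mathfrak g$. An étale subalgebra $E=K[a]$ gives an embedding $\mathfrak{sl}_2(E)\to\mathfrak g$, and hence $\varphi$. It is a field because the $K$-rank is one.

For $v\in W$, $J\otimes K_v$ contains a highest root vector, whose $M(K_v)$-orbit spans. So some rank one element has nonzero trace, and a multiple of it is a rank one idempotent. Hence there is an element of $J\otimes K_v$ whose generic minimal polynomial is separable and has a root in $K_v$.

This condition is open. By weak approximation, some $a\in J$ satisfies it at all $v\in W$. The root gives a factor $K_v$ of $E\otimes K_v$, spanned by a rank one idempotent. Finally, all subalgebras $\mathfrak{sl}_2(K_v)$ containing a long root element are conjugate. Indeed, $G(K_v)$ is transitive on rational long root lines, and triples with a given nilpositive element are conjugate. ∎

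**Lemma 6.4.** *The group $\kappa\varphi_*H_2(\mathrm{SL}_2(\mathbb A\otimes E))$ has order at most a standard constant independent of $W$.*

*Proof.* Pull back the extension, the sections and $\chi$ along $\varphi$. Let $B$ now be the internal ring of $S$-integers of $E$, and $\widehat B$ its internal profinite completion.

Choose a nonzero proper principal ideal $\mathfrak q$ so small that $\sigma$ is defined on $\mathrm{SL}_2(\widehat B,\mathfrak q)$ and agrees there with $\tilde x$ and $\tilde y$. Two sections agree on commutators, and the commutator subgroup is open by Lemma 2.1 for $\mathrm{SL}_2$. So, after shrinking $\mathfrak q$, the section $\sigma$ is equivariant under $\mathrm{SL}_2(\widehat B)$.

For $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}_2(B,\mathfrak q)$, put $[b/a]=\chi(g)$. The map $\chi$ kills $x(\mathfrak q)$ and $y(\mathfrak q)$ and is invariant under $\mathrm{SL}_2(B)$. So $[b/a]$ is well defined. It is unchanged by $b\mapsto b+ta$ for $t\in\mathfrak q$, and by $a\mapsto a+tb$ for $t\in B$. We show that it is multiplicative in $b$.

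We have $s(g)=\tilde y(c/a)\tilde h(a)\tilde x(b/a)$. Let $Z$ be the set of places dividing $a$. The preimages of the factors at $Z$ and away from $Z$ commute, since these factors are perfect.

Away from $Z$, we have $\sigma(g)=\tilde y(c/a)\sigma(h(a))\tilde x(b/a)$. So the contribution of these places to $\chi(g)$ depends only on $a$.

At $Z$, the entry $b$ is a unit, and $\sigma(g)=\tilde y(d/b)\tilde w(b)\tilde y(a/b)$. Using $\tilde x(t)=\tilde y(1/t)\tilde w(t)\tilde y(1/t)$, we find that the contribution of $Z$ is $\{a,b/a\}_Z$.

By Lemma 6.2(2), $[b/a]=f(a)\{a,b\}_Z$ for some function $f$. Taking $b=1-a$ gives $f(a)=1$. Thus $[b/a]$ is a Mennicke symbol.

We now use the theorem of Carter–Keller–Paige [Mo, Lemma 2.13, Corollary 3.5, Theorems 3.9 and 3.11]. It implies that, for an ultraproduct of rings of $S$-integers in fields of degree $k$, every universal Mennicke group has order at most $2(8k)!$. So $A_0=\chi(\mathrm{SL}_2(B,\mathfrak q))$ has bounded order.

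Modulo $A_0$, the sections $s$ and $\sigma$ agree on $\mathrm{SL}_2(B,\mathfrak q)$. By strong approximation, the formula
$$gu\mapsto s(g)\sigma(u),\qquad g\in\mathrm{SL}_2(E),\ u\in\mathrm{SL}_2(\widehat B,\mathfrak q),$$
defines a continuous section over $\mathrm{SL}_2(\mathbb A\otimes E)$. It is multiplicative on a dense subgroup, hence everywhere. So the image of $H_2$ lies in $A_0$. ∎

**Proposition 6.5.** *$A$ is finite.*

*Proof.* Let $V$ consist of $\Sigma\setminus S$ and the places dividing $n$. For hyperfinite $W$ disjoint from $V$, let $D_W$ be the commutator subgroup of the preimage of $G(K_W)$ in $G^\sharp$. It is normal and contains the lifts of $U^\pm(K_W)$. By Lemma 2.1(2), it contains $\sigma(G(O_W))$.

We have $A\cap D_W=\kappa(H_2(G(K_W)))$. Since $\kappa$ kills $H_2(G(O_W))$, Lemmas 6.2–6.4 bound the order of this group independently of $W$.

By Lemma 5.2, $A$ lies in the closure of $\bigcup_W D_W$. So any $a\in A$ can be written as $a=d\,\sigma(u)$, with $d\in D_W$ for some $W$ and $u\in\mathcal U$. Then $u\in G(K_W)\cap\mathcal U=G(O_W)$, and hence $a\in D_W$. Thus $A$ is a directed union of groups of bounded order. ∎

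## 7. Proofs of Theorem 1 and Corollary 2

Suppose the first assertion of Theorem 1 fails. For each $N$ choose a counterexample $n_N$, and let $n=[n_N]\in{}^*\mathbb N$. By (6.1) and Proposition 6.5, $\mathcal E(n)\cap G(m)$ has finite index in $G(m)$ for some $m\in{}^*\mathbb N$. Let $g_1=1,\dots,g_k$ be coset representatives.

The internal set $G(m)$ is covered by the countably many internal sets $g_i(U^+(n)U^-(n))^j$. By countable saturation, a single $j$ suffices. Hence
$$\mathcal E(n)\cap G(m)=(U^+(n)U^-(n))^j\cap G(m),$$
and this is an internal subgroup of index $k$. By Łoś's theorem, this contradicts the choice of $n_N$ for some $N\ge\max(j,k)$.

We return to standard objects. The groups $U^\pm(O_K)$ are finitely generated and nilpotent, hence boundedly generated. With $O=O_K[1/\eta]$ and $t=\lambda(\eta)$, we have
$$U^\pm(O)\subset\langle t\rangle\, U^\pm(O_K)\,\langle t\rangle.$$
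So $G(O)$ is boundedly generated. This property is invariant under commensurability, and Theorem 1 follows. ∎

Bounded generation is also unaffected by finite kernels. This gives the "if" part of Corollary 2 and, with Margulis arithmeticity, the statement on lattices.

Conversely, the anisotropic case is excluded by [CRRZ]. If $G$ is isotropic of $S$-rank one, the group is a lattice in a rank one Lie group. Its space of homogeneous quasimorphisms is then infinite-dimensional [Fu], which is incompatible with bounded generation. ∎

## 8. Proof of Theorem 3

In this section, "bounded" means bounded in terms of $\Gamma$ only.

**Lemma 8.1.** *For every finite-index $\Delta\le\Gamma$, the products of a bounded number of commutators of elements of $\Delta$ contain a finite-index subgroup.*

*Proof.* The group $\Delta$ contains some $U^\pm(n)$. By Theorem 1, it suffices to obtain some $U^\pm(n')$. In $K$-rank at least 2, use (F3).

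In rank one, Lemma 4.1 provides $\theta\in M\cap\Delta$ acting with infinite order on $\mathfrak g_\alpha$. After passing to a power, the nonzero space $(\theta^k-1)\mathfrak g_\alpha$ is independent of $k\ge1$. Every $M(K)$-conjugate of $\theta$ has a power in $\Delta\cap G(O)$. By (F4), at most $\dim G$ such powers $\theta_i$ satisfy $\sum(\theta_i-1)\mathfrak g_\alpha=\mathfrak g_\alpha$.

Boundedly many commutators in $U^+(n)$ cover $[U^+,U^+]\cap G(n_1)$ for some multiple $n_1$ of $n$. Together with the products $\prod[\theta_i,u_i]$, $u_i\in U^+(n_1)$, they cover some $U^+(n')$. The same argument applies to $U^-$. ∎

**Lemma 8.2.** *Let $X\subset\Gamma$ be symmetric, conjugation-invariant and noncentral, with $1\in X$. A bounded power of $X$ contains a subgroup of bounded index in some $G(m)$.*

*Proof.* The set $X^{2\dim G}$ is Zariski dense. So it contains $g$ with ${}^gU^+={}^uU^-$ for some $u\in U^+(K)$. Put $U_\Gamma=U^+\cap\Gamma$. By Theorem 1, conjugated by $u$, the set $(U_\Gamma\,{}^gU_\Gamma)^N$ contains a finite-index subgroup. This set lies in $X^kU_\Gamma$ with $k$ bounded.

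Commutators of elements of $X^kU_\Gamma$ lie in $X^{4k}[U_\Gamma,U_\Gamma]$. Applying Lemma 8.1 along the derived series of $U_\Gamma$, we find a finite-index subgroup in a bounded power of $X$. Now apply Theorem 1 once more. ∎

By strong approximation, the closure of $\Gamma$ in the adelic group away from $S$ is
$$\overline\Gamma=\Gamma_0\times\prod_{v\notin\Sigma}G(O_v),$$
after enlarging $\Sigma$. Here $\Gamma_0$ is compact and open in $G(K_{\Sigma\setminus S})$.

**Lemma 8.3.** *Conjugacy classes and words have bounded width in $\overline\Gamma$.*

*Proof.* First let $X\ni1$ be a symmetric invariant subset of one factor. At a place $v$ of that factor where $X$ is noncentral, take a uniformizer $\varpi$ and a fixed invariant lattice $\mathfrak g_v$. Let $k$ be maximal with $\operatorname{Ad}X\equiv1\pmod{\varpi^k}$, and let $\gamma\in X$ attain it.

By irreducibility of the adjoint representation, there are $\dim G$ conjugates $\gamma_i$ of $\gamma$ with
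$$\sum_i(\operatorname{Ad}\gamma_i-1)\mathfrak g_v\supset\varpi^{k+e}\mathfrak g_v.$$
Here $e=0$ for $v\notin\Sigma$, and $e$ is bounded for $v\in\Sigma$ by compactness. For small $Z$,
$$\log[\gamma_i,\exp Z]=(\operatorname{Ad}\gamma_i-1)Z+\varpi^kO(|Z|^2).$$
By Hensel's lemma, the products $\prod[\gamma_i,g_i]$ with $g_i$ supported at $v$ cover the congruence subgroup of level $\varpi^{k+e'}$. Here $e'$ is bounded, and $e'=1$ for $v\notin\Sigma$. For the factor $\Gamma_0$, this gives a subgroup of bounded index in $\langle X\rangle$.

For $v\notin\Sigma$, one layer remains. If $k=0$, use the bound, in terms of the rank, on covering numbers of finite simple groups of Lie type [LL].

If $k>0$, the layer is $\mathfrak g(k_v)$, and some $[\gamma,g]$ has nonzero image $Z$ in it. For a suitable root vector $Y$, the polynomial $t\mapsto\operatorname{Ad}(\exp tY)Z$ is nonconstant of bounded degree. Its finite differences produce a line, and $\dim G$ conjugates of this line span the layer.

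In every case a bounded power of $X$ contains a subgroup of bounded index in $\langle X\rangle$. By (F2), $X$ has bounded width.

For a word, the set of values in $\overline\Gamma$ is the product of the sets of values in the factors. In each factor we can move values to the left of inverses of values. So the width in $\overline\Gamma$ is at most twice the common bound, as in [Gv].

For the class of $\gamma$, put $Y=\{ab^{-1}:a,b\in\gamma^{\overline\Gamma}\}$. This is a product of symmetric invariant sets containing 1, so it has bounded width. The argument above uses only elements of $Y$. It therefore shows that $\gamma$ has bounded order modulo $\langle Y\rangle$, where it is central. So the class has bounded width. ∎

To finish, let $X$ be a conjugacy class or the set of values of a word in $\Gamma$, with inverses and 1 added. If $X$ is central, its width is at most the order of the centre.

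Otherwise take $m$ from Lemma 8.2. By Lemma 8.3, $\langle X\rangle\subset X^kG(m)$ with $k$ bounded. So boundedly many translates of a bounded power of $X$ cover $\langle X\rangle$. Theorem 3 follows from (F2). ∎

## References

- [AM1] N. Avni, C. Meiri, *Words have bounded width in SL(n,Z)*, Compos. Math. 155 (2019).
- [AM2] N. Avni, C. Meiri, *Conjugacy width in uniform higher rank arithmetic groups*, arXiv:2304.13173.
- [AM3] N. Avni, C. Meiri, *Bounded generation for SL_n(Λ)*, arXiv:2504.15383.
- [Ay] R. Ayoub, *On Rademacher's extension of the Goldbach–Vinogradoff theorem*, Trans. AMS 74 (1953).
- [Bo1] M. Borovoi, *Abelianization of the second nonabelian Galois cohomology*, Duke Math. J. 72 (1993).
- [Bo2] M. Borovoi, *The Brauer–Manin obstructions for homogeneous spaces with connected or abelian stabilizer*, J. reine angew. Math. 473 (1996).
- [CK] D. Carter, G. Keller, *Bounded elementary generation of SL_n(O)*, Amer. J. Math. 105 (1983).
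- [CLM] V. Chernousov, L. Lifschitz, D. W. Morris, *Almost-minimal nonuniform lattices of higher rank*, Michigan Math. J. 56 (2008).
- [CM] V. Chernousov, A. Merkurjev, *R-equivalence and special unitary groups*, J. Algebra 209 (1998).
- [CRRZ] P. Corvaja, A. Rapinchuk, J. Ren, U. Zannier, *Non-virtually abelian anisotropic linear groups are not boundedly generated*, Invent. Math. 227 (2022).
- [CTS] J.-L. Colliot-Thélène, J.-J. Sansuc, *La R-équivalence sur les tores*, Ann. Sci. ENS 10 (1977).
- [De] V. Deodhar, *On central extensions of rational points of algebraic groups*, Amer. J. Math. 100 (1978).
- [ER] I. Erovenko, A. Rapinchuk, *Bounded generation of S-arithmetic subgroups of isotropic orthogonal groups over number fields*, J. Number Theory 119 (2006).
- [Fu] K. Fujiwara, *The second bounded cohomology of a group acting on a Gromov-hyperbolic space*, Proc. LMS 76 (1998).
- [Gi] P. Gille, *Le problème de Kneser–Tits*, Astérisque 326 (2009).
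- [Gv] P. Gvozdevsky, *Verbal width in arithmetic Chevalley groups*, arXiv preprint, 2024.
- [Ja] N. Jacobson, *Structure and Representations of Jordan Algebras*, AMS, 1968.
- [LL] R. Lawther, M. Liebeck, *On the diameter of a Cayley graph of a simple group of Lie type based on a conjugacy class*, J. Combin. Theory A 83 (1998).
- [Me] A. Merkurjev, *The norm principle for algebraic groups*, St. Petersburg Math. J. 7 (1996).
- [Mo] D. W. Morris, *Bounded generation of SL(n,A) (after D. Carter, G. Keller and E. Paige)*, New York J. Math. 13 (2007).
- [MRS] A. Morgan, A. Rapinchuk, B. Sury, *Bounded generation of SL_2 over rings of S-integers with infinitely many units*, Algebra Number Theory 12 (2018).
- [PlR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.
- [PrR] G. Prasad, A. Rapinchuk, *On the congruence kernel for simple algebraic groups*, Proc. Steklov Inst. Math. 292 (2016).
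- [St] R. Steinberg, *Lectures on Chevalley Groups*, Yale, 1968.
- [Su] A. Suslin, *Torsion in K_2 of fields*, K-Theory 1 (1987).
- [Ta] O. Tavgen, *Bounded generation of Chevalley groups over rings of algebraic S-integers*, Math. USSR-Izv. 36 (1991).
- [Ti] J. Tits, *Classification of algebraic semisimple groups*, Proc. Sympos. Pure Math. 9 (1966).
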